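\documentclass{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tria}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Adaptivity without nestedness]{Adaptive finite elements without nestedness: Optimal rates for every bulk parameter}
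\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{adaptive finite element method, optimal convergence rates, non-nested spaces, D\"orfler marking, singular Zienkiewicz element, interior penalty method}
\subjclass[2020]{65N30, 65N50, 65N12}

\begin{abstract}
We prove that the standard adaptive loop for $(-\Delta)^mu=f$ converges with optimal rates for every symmetric finite element method that is local, stable, and passes the patch test. The result holds in every dimension and for every bulk parameter $\theta\in(0,1)$. The discrete spaces need not be nested, conforming, or piecewise polynomial. Applications include the singular Zienkiewicz tetrahedron, the unmodified Argyris, Hsieh--Clough--Tocher, and \v{Z}en\'{\i}\v{s}ek elements, and interior penalty methods with any stable penalty. For Lagrange elements the result removes the smallness condition on the bulk parameter.
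\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Solutions to elliptic problems on polyhedral domains are singular at edges and corners, so that finite elements need locally refined meshes. These are usually generated by the loop solve--estimate--mark--refine with D\"orfler's bulk criterion \cite{Doerfler96}. The rate optimality of this loop was established for Lagrange elements in \cite{Stevenson07,CKNS08}, building on \cite{BDD04}, and was condensed into axioms in \cite{CFPP14}. The theory has two requirements. Successive discrete solutions must be almost orthogonal, which is normally derived from nested spaces, and the bulk parameter must be small. Storn's singular Zienkiewicz tetrahedron \cite{Storn26}, an $H^2$-conforming element with only 16, 28, or 32 degrees of freedom, lies outside this theory: the restriction of a rational shape function to a smaller tetrahedron is in general no longer a shape function.

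We show that both requirements can be dropped. Consider any symmetric discretization of the polyharmonic Dirichlet problem that is local, stable, and consistent of degree $k$ in the sense of Definition~\ref{def:method}, and any bulk parameter $\theta\in(0,1)$. If the solution and the data can be approximated with rate $s$ by piecewise polynomials on bisection meshes, then the adaptive loop converges with rate $s$ (Theorem~\ref{thm:optimal}). This answers three questions which, to our knowledge, were open.

\begin{enumerate}
\item The classical $C^1$ elements are not nested, because of supersmoothness, macroelement splits, or rational functions. Carstensen and Hu \cite{CarstensenHu21} obtain optimal rates for the Argyris triangle after enlarging the space so that it becomes nested. We obtain them for the unmodified elements, in three dimensions as well as in two.
\item Optimal rates for the interior penalty method are proved in \cite{BonitoNochetto10} under a largeness condition on the penalty that goes beyond stability. A similar condition on the stabilization appears for virtual elements in \cite{BCNVV23}. For all stable penalties one has convergence without rates \cite{KreuzerGeorgoulis18,DGK19}, and a contraction for a lowest-order variant \cite{GudiGuzman14}. We show that stability suffices for optimal rates.
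\item Diening and Kreuzer \cite{DieningKreuzer21} ask whether the smallness of $\theta$ is necessary. They show by an example, which does not come from a differential equation, that the axioms of \cite{CFPP14} alone do not permit its removal. We show that it is unnecessary for the Poisson and polyharmonic problems. This concerns even piecewise affine Lagrange elements.
\end{enumerate}

Section~\ref{sec:methods} defines the class of methods and the adaptive loop. Section~\ref{sec:multilevel} introduces multilevel coordinates that do not depend on the mesh. In Section~\ref{sec:representation} we observe that, by the patch test, bisecting one edge changes the discrete problem in a single diagonal block of these coordinates. Every discrete solution is then approximated, uniformly in the mesh, by a fixed number of Richardson steps. Section~\ref{sec:convergence} draws two conclusions. The discrete solutions along any sequence of refinements form a uniformly totally bounded set, which replaces orthogonality. Moreover, the effect of $n$ bisections is concentrated on $O(n)$ coordinates, which replaces the smallness of $\theta$. Section~\ref{sec:applications} contains the applications.

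The closest earlier work is due to Feischl, who used wavelet-type bases in the analysis of adaptive finite elements \cite{Feischl19} and derived a relaxed quasi-orthogonality from inf-sup stability for nested spaces \cite{Feischl22}. Our compactness argument can be viewed as a quantitative form of the plain convergence proofs in \cite{MSV08,KreuzerGeorgoulis18}. The multilevel norm and the passage to a redundant coordinate space are classical \cite{Oswald94}. Sparse approximation of operators underlies adaptive wavelet methods \cite{CDD01}, and its transfer to inverses by polynomial approximation goes back to \cite{DMS84}. Companion operators are used as in \cite{VeeserZanotti19}, and the final counting argument is that of \cite{Stevenson07}.

\section{Local finite element methods}\label{sec:methods}
Let $d\geq2$ and $m\geq1$, and let $\Omega\subset\mathbb R^d$ be a bounded polyhedral Lipschitz domain, scaled such that $\operatorname{diam}\Omega\leq1$. We set $H\coloneqq H_0^m(\Omega)$ and $L\coloneqq(-\Delta)^m$. Functions on $\Omega$ are extended by zero. We write $\|\cdot\|_\omega$ for the norm in $L^2(\omega)$ and omit $\omega=\Omega$. Given $f\in L^2(\Omega)$, let $u\in H$ solve
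\begin{align*}
a(u,y)\coloneqq\int_\Omega D^mu:D^my=\int_\Omega fy\qquad\text{for all }y\in H.
\end{align*}

\subsection{Bisection}
Let $\tria_0$ be a triangulation of $\Omega$ that satisfies the matching condition of \cite[Sec.~4]{Stevenson08}. Let $\mathbb T$ be the set of its conforming refinements by the bisection rule of Maubach and Traxler, let $\mathbb F$ be the set of all simplices occurring in them, and set $h_T\coloneqq|T|^{1/d}$. An \emph{elementary step} passes from one mesh in $\mathbb T$ to another by bisecting once each simplex around one edge. We use the following properties from \cite{Traxler97,Stevenson08,CKNS08}.
\begin{itemize}
\item[(B1)] The set $\mathbb F$ is finite up to translations and dilations.
\item[(B2)] Each refinement in $\mathbb T$ of a mesh $\tria\in\mathbb T$ is reached from $\tria$ by elementary steps.
\item[(B3)] Any $\tria,\tria'\in\mathbb T$ have a common refinement in $\mathbb T$ with at most $\#\tria+\#\tria'-\#\tria_0$ simplices.
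\item[(B4)] If each $\tria_{j+1}$ is the coarsest refinement of $\tria_j$ in $\mathbb T$ in which all simplices of $\cM_j\subset\tria_j$ are bisected, then $\#\tria_\ell-\#\tria_0\leq C\sum_{j<\ell}\#\cM_j$ with $C=C(\tria_0)$.
\end{itemize}
For $\cU\subset\tria$, the patch $\cN(\cU)$ consists of the simplices in $\tria$ that intersect a simplex in $\cU$. We denote the $j$-fold iterate by $\cN^j$ and the union of the simplices in $\cN^j(T)$ by $\omega^j(T)$, with $\omega(T)\coloneqq\omega^1(T)$. If $T$ belongs to a refinement of $\tria$ and is contained in $S\in\tria$, then $\omega^j(T)$, formed in the finer mesh, is contained in $\omega^j(S)$.

The \emph{configuration} of a patch is the patch together with the list of its subsimplices in $\partial\Omega$. Since $\Omega$ is Lipschitz, the simplices that contain a given subsimplex are connected through faces. Hence (B1) shows that, for fixed $j$, there are only finitely many configurations $\cN^j(T)$ up to translations and dilations. Suppose that the configuration determines a finite-dimensional space and two seminorms on it with the same behavior under dilations. If the first seminorm vanishes on the kernel of the second, it is therefore bounded by a uniform multiple of the second. We refer to this argument as \emph{scaling}.

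\subsection{The class of methods}
Fix integers $k\geq m$ and $r\geq2m-1$, and let $\cP_k$ denote the polynomials of degree at most $k$. On a face $F$ with diameter $h_F$ and normal $\nu$, let $[\cdot]$ be the jump if $F$ is interior and the trace otherwise. Set $r_F\coloneqq r$ for interior faces and $r_F\coloneqq m-1$ for boundary faces. For $\cU\subset\tria$, let $K(\cU)$ be the space of piecewise polynomials $p$ of degree at most $k$ on $\cU$ with
\begin{align*}
[\partial_\nu^jp]=0\qquad\text{for }j=0,\dots,r_F
\end{align*}
on each face $F$ that is shared by two simplices of $\cU$ or is a boundary face of a simplex in $\cU$. These conditions persist under restriction and under refinement. Differential operators act piecewise, and the discrete energy norm is
\begin{align*}
\|v\|_\tria^2\coloneqq\sum_{T\in\tria}\|D^mv\|_T^2+\sum_F\sum_{j=0}^{m-1}h_F^{2j+1-2m}\|[D^jv]\|_F^2.
\end{align*}

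A method consists of the following data. Each $T\in\mathbb F$ carries a finite-dimensional space $P(T)$ with $\cP_k\subset P(T)\subset H^m(T)$. Each $\tria\in\mathbb T$ carries a projection $\cA_\tria$ of $P(\tria)\coloneqq\prod_{T\in\tria}P(T)$ onto a subspace $V(\tria)$, and a sum $a_\tria=\sum_{T\in\tria}a_T$ of symmetric bilinear forms on $P(\tria)$. In the examples, $\cA_\tria$ averages degrees of freedom.

\begin{definition}[Admissible method]\label{def:method}
We call the method admissible if it has the following properties.
\begin{itemize}
\item[(M1)] \emph{Locality.} The map $v\mapsto(\cA_\tria v)|_T$ and the form $a_T$ involve only restrictions to $\omega(T)$ and are determined by the configuration of $\cN(T)$. They and the spaces $P(T)$ are compatible with translations and dilations, where $a_T$ scales like $\int_TD^mv:D^m\phi$.
\item[(M2)] \emph{Consistency.} Let $p\in P(\tria)$.
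\begin{itemize}
\item[(a)] If $p$ restricts to an element of $K(\cN(T))$, then $\cA_\tria p=p$ on $T$.
\item[(b)] If $\phi\in V(\tria)$ vanishes on all simplices outside $\cU\subset\tria$ and $p$ restricts to an element of $K(\cN^2(\cU))$, then $a_\tria(p,\phi)=\int_\Omega(Lp)\phi$.
\item[(c)] If $\omega(T)\subset\Omega$, then $a_T(q,\cdot)=0$ for $q\in\cP_{m-1}$, and $a_T(q,q')=\int_TD^mq:D^mq'$ for $q,q'\in\cP_m$.
\end{itemize}
\item[(M3)] \emph{Stability.} There is $c>0$ with $a_\tria(v,v)\geq c\|v\|_\tria^2$ for all $\tria\in\mathbb T$ and $v\in V(\tria)$.
\end{itemize}
\end{definition}

Conditions (b) and (c) are the patch test. From now on the method is admissible. The constants in $\lesssim$ and $\eqsim$ depend only on $\tria_0$, $m$, $k$, $r$, and the method, unless stated otherwise. The discrete solution $u_\tria\in V(\tria)$ is defined by
\begin{align*}
a_\tria(u_\tria,\phi)=\int_\Omega f\phi\qquad\text{for all }\phi\in V(\tria).
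\end{align*}

\subsection{The adaptive loop}
Let $\pi$ be the $L^2$ projection onto piecewise polynomials of degree at most $k$. For $v\in P(\tria)$ and $T\in\tria$ we set
\begin{align}\label{eq:estimator}
\begin{aligned}
\eta_\tria(T;v,f)^2&\coloneqq h_T^{2m}\|f-L\pi v\|_T^2+h_T^{-2m}\|v-\pi v\|_T^2\\
&\quad+\sum_{F\subset\partial T}\sum_{j=0}^{r_F}h_T^{2j+1-2m}\|[\partial_\nu^j\pi v]\|_F^2.
\end{aligned}
\end{align}
For $P(T)=\cP_k$ and $r=2m-1$ this is the usual residual estimator. For a set of simplices we sum the squares. We omit the set if it is $\tria$, and we omit $(v,f)$ if $v=u_\tria$.

Fix $\theta\in(0,1]$ and $C_{\min}\geq1$. For $\ell=0,1,\dots$ the adaptive loop computes $u_\ell\coloneqq u_{\tria_\ell}$ and $\eta_\ell\coloneqq\eta_{\tria_\ell}$, selects $\cM_\ell\subset\tria_\ell$ with
\begin{align}\label{eq:Doerfler}
\theta\eta_\ell^2\leq\eta_\ell(\cM_\ell)^2
\end{align}
and with at most $C_{\min}$ times the least possible cardinality, and generates $\tria_{\ell+1}$ as in (B4).

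\begin{lemma}[Distance to local solutions]\label{lem:distance}
For fixed $j$ and all $v\in P(\tria)$ and $T\in\tria$ there is $p\in K(\cN^j(T))$ with
\begin{align*}
h_T^{-m}\|v-p\|_{\omega^j(T)}+h_T^m\|f-Lp\|_{\omega^j(T)}\lesssim\eta_\tria(\cN^j(T);v,f).
\end{align*}
\end{lemma}
\begin{proof}
Let $p$ be the $L^2$ projection of $v$ onto $K(\cN^j(T))$. If the terms $v-\pi v$ in \eqref{eq:estimator} and the jumps that define this space vanish, then $v=p$. Scaling thus bounds the first addend. For the second, write $f-Lp=(f-L\pi v)+L\pi(v-p)$ and apply an inverse estimate.
\end{proof}

\section{Multilevel coordinates}\label{sec:multilevel}
For a closed dyadic cube $Q$ with side length $h_Q$, let $Q^*$ and $Q^{**}$ be the concentric closed cubes with side lengths $3h_Q$ and $5h_Q$. For $i\geq0$, let $\cD_i$ contain the dyadic cubes with $h_Q=2^{-i}$ and $Q^*\cap\overline\Omega\neq\emptyset$, and set $\cD\coloneqq\bigcup_i\cD_i$. Given $y\in L^2(\Omega)$, let $q_Qy$ be its $L^2(Q^*)$ projection onto $\cP_m$ if $Q^*\subset\Omega$, and set $q_Qy\coloneqq0$ otherwise. We define
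\begin{align*}
W_Qy\coloneqq h_Q^{-m}(y-q_Qy)|_{Q^*},\qquad Wy\coloneqq(W_Qy)_{Q\in\cD},\qquad Y\coloneqq\bigoplus_{Q\in\cD}L^2(Q^*).
\end{align*}
The sum is a Hilbert sum, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. The support of $z\in Y$ is the set of cubes with $z_Q\neq0$.

\begin{lemma}[Analysis]\label{lem:analysis}
We have $\|Wy\|\lesssim\|D^my\|$ for all $y\in H$.
\end{lemma}
\begin{proof}We first note that every $y\in L^2(\Omega)$ satisfies
\begin{align}\label{eq:WQ}
\|W_Qy\|_{Q^*}\lesssim h_Q^{-m}\min_{q\in\cP_m}\|y-q\|_{Q^{**}}.
\end{align}
This is clear if $Q^*\subset\Omega$. Otherwise $Q^*$ meets $\partial\Omega$, so $Q^{**}\setminus\Omega$ contains a ball $B$ of radius $\eqsim h_Q$. Then $\|q\|_{Q^{**}}\lesssim\|q\|_B=\|y-q\|_B$, which gives \eqref{eq:WQ}.

Let $y\in H$, and let $y^i$ be obtained by restricting its Fourier transform to $|\xi|\leq2^i$. The Bramble--Hilbert lemma and the bounded overlap of the cubes on one level yield
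\begin{align*}
\sum_{Q\in\cD_i}\|W_Qy\|_{Q^*}^2&\lesssim2^{-2i}\|D^{m+1}y^i\|_{\mathbb R^d}^2+2^{2im}\|y-y^i\|_{\mathbb R^d}^2\\
&\lesssim\int_{\mathbb R^d}\min\{2^{-i}|\xi|,2^i/|\xi|\}^2\,|\xi|^{2m}|\widehat y(\xi)|^2\,\mathrm d\xi.
\end{align*}
Summation over $i$ concludes the proof.
\end{proof}

For the converse direction, let $X_Q$ be the space of functions $c\in H^{m+1}(\mathbb R^d)$ that vanish outside $Q^*\cap\Omega$, with norm $h_Q\|D^{m+1}c\|$. On the Hilbert sum $X\coloneqq\bigoplus_{Q\in\cD}X_Q$ we set
\begin{align*}
\Sigma_jc\coloneqq\sum_{Q\in\cD_j}c_Q,\qquad\Sigma\coloneqq\sum_{j\geq0}\Sigma_j,\qquad M\coloneqq W\Sigma.
\end{align*}
We call an operator between such sums \emph{sparse} if the number of nonzero blocks in each row and each column is bounded. Products and adjoints of sparse operators are sparse.

\begin{lemma}[Synthesis]\label{lem:synthesis}
The operators $\Sigma\colon X\to L^2(\Omega)$ and $M\colon X\to Y$ are bounded, and $M$ is a limit of bounded sparse operators in the operator norm. For every $y\in H$ there is $c\in X$ with $\Sigma c=y$ and $\|c\|_X\lesssim\|D^my\|$.
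\end{lemma}
\begin{proof}
\textit{Step 1 (Sparse approximation).} Friedrichs' inequality and bounded overlap give
\begin{align*}
2^{jm}\|\Sigma_jc\|+2^{-j}\|D^{m+1}\Sigma_jc\|\lesssim\|c\|_X.
\end{align*}
In particular, $\Sigma$ is bounded. By \eqref{eq:WQ}, the operator $W_i\coloneqq(W_Q)_{Q\in\cD_i}$ satisfies
\begin{align*}
\|W_i\Sigma_jc\|\lesssim\min\{2^{im}\|\Sigma_jc\|,2^{-i}\|D^{m+1}\Sigma_jc\|\}\lesssim2^{-|i-j|}\|c\|_X.
\end{align*}
Let $M_n$ be the part of $M$ that maps each level $j$ to level $j+n$. Different levels are orthogonal, so $\|M_n\|\lesssim2^{-|n|}$. The block of $M_n$ for two cubes $Q_1,Q_2$ vanishes unless $Q_1^*$ meets $Q_2^*$. Hence each $M_n$ is sparse, and $M=\sum_{n\in\mathbb Z}M_n$ converges in norm.

\textit{Step 2 (Decomposition).} On each level choose a smooth partition of unity $(\varphi_Q)$ with $\supp\varphi_Q\subset Q^*$, consisting of translates and dilates of one function. Set $y_i\coloneqq\sum_{Q\in\cD_i}\varphi_Q\,q_Qy\in C_c^\infty(\Omega)$. Then $y_0=0$ and
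\begin{align*}
2^{im}\|y-y_i\|\lesssim\|W_iy\|.
\end{align*}
Define $c_Q\coloneqq0$ on level zero and $c_Q\coloneqq\varphi_Q(y_i-y_{i-1})$ for $Q\in\cD_i$ with $i\geq1$. The sum telescopes to $y$. Up to translations and dilations, the functions $c_Q$ lie in one finite-dimensional space. An inverse estimate and Lemma~\ref{lem:analysis} thus give
\begin{align*}
\|c\|_X^2&\lesssim\sum_{i\geq1}2^{2im}\|y_i-y_{i-1}\|^2\lesssim\|Wy\|^2\lesssim\|D^my\|^2.\qedhere
\end{align*}
\end{proof}

By shape regularity, the diameter of $\omega^9(T)$ is $\lesssim h_T$ in every mesh that contains $T$. We can therefore assign to each $T\in\mathbb F$ a cube $Q(T)\in\cD$ with
\begin{align}\label{eq:QT}
h_{Q(T)}\eqsim h_T\qquad\text{and}\qquad\omega^9(T)\subset Q(T)^*\quad\text{in every such mesh}.
\end{align}
Each cube is assigned to a bounded number of simplices. We abbreviate $|z|_T\coloneqq\|z_{Q(T)}\|_{Q(T)^*}$ and obtain
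\begin{align}\label{eq:Bessel}
\sum_{T\in\mathbb F}|z|_T^2\lesssim\|z\|^2\qquad\text{for all }z\in Y.
\end{align}

\section{Representation of the discrete solutions}\label{sec:representation}
\subsection{Interpolation and companion}
Let $\Pi_\tria$ be the $L^2$ projection onto $P(\tria)$ and set $I_\tria\coloneqq\cA_\tria\Pi_\tria\colon L^2(\Omega)\to V(\tria)$. By (M1) and scaling, $\|I_\tria x\|_T\lesssim\|x\|_{\omega(T)}$. By (M2a), we have $I_\tria p=p$ on $T$ whenever $p$ restricts to an element of $K(\cN(T))$.

For each vertex $\zeta$ of $\tria$, with hat function $\lambda_\zeta$, choose a smooth function $\chi_\zeta\geq0$ on $\overline\Omega$ that equals one where $\lambda_\zeta\geq1/(d+1)$ and zero where $\lambda_\zeta\leq1/(2d+2)$. We make this choice once for each of the finitely many shapes of vertex stars. Then $\psi_\zeta\coloneqq\chi_\zeta/\sum_{\zeta'}\chi_{\zeta'}$ is a smooth partition of unity with $|D^j\psi_\zeta|\lesssim h_T^{-j}$ on $T$ for $j\leq m$.

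\begin{lemma}[Companion]\label{lem:companion}
There is a linear map $E\colon P(\tria)\to H$ with $I_\tria Ev=v$ for all $v\in V(\tria)$, and with $Ep=p$ on $T$ whenever $p$ restricts to an element of $K(\cN(T))$. All $v\in P(\tria)$ satisfy
\begin{align}
&\sum_{j=0}^mh_T^j\|D^jEv\|_T\lesssim\|v\|_{\omega(T)}\qquad\text{for all }T\in\tria,\label{eq:Elocal}\\
&\|D^mEv\|\lesssim\|v\|_\tria\qquad\text{and}\qquad\|Ev-v\|_\tria\lesssim\eta_\tria(v,f).\label{eq:Eglobal}
\end{align}
\end{lemma}
\begin{proof}
Let $\tria_\zeta$ be the set of simplices containing the vertex $\zeta$, and let $p_\zeta$ be the $L^2$ projection of $v$ onto $K(\tria_\zeta)$. The function $\psi_\zeta p_\zeta$ is piecewise smooth, and its jumps and boundary traces of order less than $m$ vanish. Hence it belongs to $H$. Let $b_T$ be the $m$-th power of the product of the barycentric coordinates of $T$, extended by zero, and set
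\begin{align*}
Ev\coloneqq\sum_\zeta\psi_\zeta p_\zeta+\sum_{T\in\tria}b_Tv_T.
\end{align*}
Since $b_T>0$ in the interior of $T$, there are unique $v_T\in P(T)$ with $\Pi_\tria Ev=v$. This gives $I_\tria Ev=v$ on $V(\tria)$. If $v$ restricts to an element of $K(\cN(T))$, then $p_\zeta=v$ for all vertices of $T$, so $v_T=0$ and $Ev=v$ on $T$.

Scaling yields \eqref{eq:Elocal}. Suppose that the contributions to $\|v\|_\tria$ of the simplices in $\cN(T)$, of their shared faces, and of their boundary faces vanish. Then $v$ is a single polynomial in $\cP_{m-1}\cap K(\cN(T))$, so $D^mEv=0$ on $T$. Scaling gives the first bound in \eqref{eq:Eglobal}. The contributions of $T$ and its faces to $\|Ev-v\|_\tria$ vanish for $v\in K(\cN(T))$. Thus scaling and Lemma~\ref{lem:distance} give the second bound.
\end{proof}

\subsection{One elementary step}
For $x,g,y\in L^2(\Omega)$ and $T\in\tria$ we define
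\begin{align*}
R_\tria(x,g;y)&\coloneqq\int_\Omega g\,I_\tria y-a_\tria(I_\tria x,I_\tria y),\\
\delta_\tria(T;x,g)&\coloneqq\min_{p\in K(\cN^9(T))}\big(h_T^{-m}\|x-p\|_{\omega^9(T)}+h_T^m\|g-Lp\|_{\omega^9(T)}\big).
\end{align*}
The quantity $\delta_\tria$ is a seminorm in $(x,g)$. The polynomial $q_{Q(T)}x$ belongs to $K(\cN^9(T))$, because it is zero if this patch meets the boundary. It is annihilated by $L$, and therefore
\begin{align}\label{eq:deltaW}
\delta_\tria(T;x,0)\lesssim|Wx|_T.
\end{align}
The seminorm $\eta_\tria(\cN(T);I_\tria x,g)$ is unchanged if we subtract $(p,Lp)$ from $(x,g)$ for some $p\in K(\cN^9(T))$. Inverse estimates thus show
\begin{align}\label{eq:etadelta}
\eta_\tria(\cN(T);I_\tria x,g)\lesssim\delta_\tria(T;x,g).
\end{align}

\begin{lemma}[Elementary step]\label{lem:step}
Let $\tria'$ arise from $\tria$ by an elementary step that bisects $T\in\tria$. Then all $x,g,y\in L^2(\Omega)$ satisfy
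\begin{align*}
|R_{\tria'}(x,g;y)-R_\tria(x,g;y)|\lesssim\delta_\tria(T;x,g)\,|Wy|_T.
\end{align*}
\end{lemma}
\begin{proof}
We denote the difference by $\Gamma(x,g;y)$ and write $\omega^j$ for the patch $\omega^j(T)$ in $\tria$. All bisected simplices lie in $\omega^1$. By (M1), the two interpolants agree outside $\omega^2$, and the terms $a_S$ with $S\notin\cN^3(T)$ cancel. The remaining terms involve $x,g,y$ only on $\omega^5$, and scaling gives
\begin{align}\label{eq:GammaBound}
|\Gamma(x,g;y)|\lesssim\big(h_T^{-m}\|x\|_{\omega^5}+h_T^m\|g\|_{\omega^5}\big)h_T^{-m}\|y\|_{\omega^5}.
\end{align}

Let $p\in K(\cN^9(T))$. We claim that $\Gamma(p,Lp;y)=0$. We may assume that $y$ vanishes outside $\omega^5$. Then both interpolants of $y$ vanish outside $\omega^6$, while both interpolants of $p$ equal $p$ on $\omega^8$. By (M2b), both $R_\tria(p,Lp;y)$ and $R_{\tria'}(p,Lp;y)$ are zero.

Next, let $q\coloneqq q_{Q(T)}y$. Its two interpolants agree, so the load terms in $\Gamma(x,g;q)$ cancel. Symmetry, $Lq=0$, and the claim yield
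\begin{align*}
\Gamma(x,g;q)=\Gamma(x,0;q)=\Gamma(q,Lq;x)=0.
\end{align*}
Hence $\Gamma(x,g;y)=\Gamma(x-p,g-Lp;y-q)$, and \eqref{eq:GammaBound} concludes the proof.
\end{proof}

Let $\mathbb F(\tria)$ be the set of all simplices in $\tria$ and its refinements. The next lemma sums the quantities $\delta$ over all of these simplices at once.

\begin{lemma}[Summability]\label{lem:summability}
Let $v\in P(\tria)$ and $w\coloneqq Ev$. There are numbers $\gamma_T\geq0$ such that $\delta_{\tria'}(T;w,f)\lesssim\gamma_T$ for every refinement $\tria'$ of $\tria$, including $\tria$ itself, and every $T\in\tria'$, and such that
\begin{align*}
\sum_{T\in\mathbb F(\tria)}\gamma_T^2\lesssim\eta_\tria(v,f)^2.
\end{align*}
\end{lemma}
\begin{proof}
Fix $S\in\tria$ and take $p_S\in K(\cN^{11}(S))$ from Lemma~\ref{lem:distance}, extended by zero. Let $\psi_S$ be the sum of the functions $\psi_\zeta$ over all vertices in $\omega^9(S)$. It equals one on $\omega^9(S)$ and vanishes outside $\omega^{10}(S)$. We set
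\begin{align*}
w_S\coloneqq\psi_SE(v-p_S)\in H\qquad\text{and}\qquad f_S\coloneqq(f-Lp_S)\mathbf 1_{\omega^9(S)}.
\end{align*}
On $\omega^9(S)$ we have $w=p_S+w_S$ and $f=Lp_S+f_S$. The bound \eqref{eq:Elocal} gives
\begin{align}\label{eq:wS}
\|D^mw_S\|+h_S^m\|f_S\|\lesssim\eta_\tria(\cN^{11}(S);v,f).
\end{align}
For $T\in\mathbb F(\tria)$ with $T\subset S$ we define
\begin{align*}
\gamma_T\coloneqq|Ww_S|_T+h_T^m\|f_S\|_{Q(T)^*}.
\end{align*}
The choice $p=p_S+q_{Q(T)}w_S$ shows $\delta_{\tria'}(T;w,f)\lesssim\gamma_T$. We apply \eqref{eq:Bessel} and Lemma~\ref{lem:analysis} to the first addend. For the second we use the bounded overlap on each level and a geometric series. This yields
\begin{align*}
\sum_{T\subset S}\gamma_T^2\lesssim\|D^mw_S\|^2+h_S^{2m}\|f_S\|^2.
\end{align*}
It remains to insert \eqref{eq:wS} and to sum over $S$.
\end{proof}

\subsection{Chains of refinements}
A \emph{chain} is a sequence $\tria=\cS_0,\cS_1,\dots$ in which $\cS_{n+1}$ arises from $\cS_n$ by an elementary step. We choose a simplex $T_n$ that is bisected in this step. These simplices are pairwise distinct. We abbreviate $I_i\coloneqq I_{\cS_i}$.

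\begin{lemma}[Block structure]\label{lem:blocks}
Let $v$, $w$, and $\gamma_T$ be as in Lemma~\ref{lem:summability}. For each chain starting at $\tria$ there are self-adjoint block diagonal operators $B_i$ on $Y$ with finitely many nonzero blocks, and vectors $g_i\in Y$ with $\#\supp g_i\leq i$, such that all $x,y\in L^2(\Omega)$ satisfy
\begin{align}
a_{\cS_i}(I_ix,I_iy)&=\langle B_iWx,Wy\rangle,\label{eq:Bi}\\
R_{\cS_i}(w,f;y)&=R_\tria(w,f;y)+\langle g_i,Wy\rangle.\label{eq:gi}
\end{align}
Moreover, $\|B_i\|\lesssim1$ and $\|g_i\|\lesssim\eta_\tria(v,f)$, and for all $i<j$ and $z\in Y$ we have
\begin{align}\label{eq:increments}
\|g_j-g_i\|^2+\|(B_j-B_i)z\|^2\lesssim\sum_{n=i}^{j-1}\big(\gamma_{T_n}^2+|z|_{T_n}^2\big).
\end{align}
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:step} and~\ref{lem:summability}, step $n$ changes the functional $R(w,f;y)$ by at most a multiple of $\gamma_{T_n}|Wy|_{T_n}$. This change is therefore the inner product of $W_{Q(T_n)}y$ with a function of norm $\lesssim\gamma_{T_n}$. Let $g_i$ be the sum of these functions over $n<i$, each placed in the block $Q(T_n)$.

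Lemma~\ref{lem:step} with $g=0$ and \eqref{eq:deltaW} show that an elementary step which bisects $T$ changes the left-hand side of \eqref{eq:Bi} by at most a multiple of $|Wx|_T|Wy|_T$. This change is thus represented by a self-adjoint operator of norm $\lesssim1$ in the block $Q(T)$. The form on $\tria_0$ is bounded on $L^2(\Omega)$. It is represented in one block $Q\in\cD_0$ with $\Omega\subset Q^*$, for which $W_Qx=x$. Let $B_i$ be the sum of these operators along a chain from $\tria_0$ to $\tria$, followed by the first $i$ steps of the given chain.

Each simplex is bisected at most once, so each block receives a bounded number of contributions. This proves the estimates.
\end{proof}

We now solve the discrete problems along a chain in the coordinates of Section~\ref{sec:multilevel}. The operator $G\coloneqq MM^*$ on $Y$ does not depend on any mesh.

\begin{proposition}[Representation]\label{prop:representation}
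Let $\gamma_T$, $B_i$, and $g_i$ be as in Lemma~\ref{lem:blocks} with $v=u_\tria$. There are $z_i\in Y$ with $\|z_i\|\lesssim\eta_\tria$ and the following properties.
\begin{itemize}
\item[(i)] Every $T\in\cS_i$ satisfies $\eta_{\cS_i}(\cN(T))\lesssim\gamma_T+|z_i|_T$.
\item[(ii)] If $T\in\tria$ and no simplex of $\cN^2(T)\subset\tria$ is bisected in $\cS_i$, then $\eta_\tria(T)-\eta_{\cS_i}(T)\lesssim|z_i|_T$.
\item[(iii)] There are uniform constants $\tau>0$ and $\kappa\in(0,1)$ such that the iterates
\begin{align}\label{eq:Richardson}
z_i^0\coloneqq0,\qquad z_i^{n+1}\coloneqq z_i^n+\tau G(g_i-B_iz_i^n)
\end{align}
satisfy $\|z_i-z_i^n\|\lesssim\kappa^n\eta_\tria$ for all $i$ and $n$.
\end{itemize}
\end{proposition}
\begin{proof}
Set $\Phi_i\coloneqq I_i\Sigma\colon X\to V(\cS_i)$ and $A_i\coloneqq M^*B_iM$. By \eqref{eq:Bi}, we have
\begin{align*}
\langle A_ic,c'\rangle_X=a_{\cS_i}(\Phi_ic,\Phi_ic')\qquad\text{for all }c,c'\in X.
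\end{align*}
Thus $A_i$ is self-adjoint, is uniformly bounded, and maps into $X_i\coloneqq(\ker\Phi_i)^\perp$. Let $c\in X_i$. Lemma~\ref{lem:synthesis}, applied to the companion of $\Phi_ic$ on $\cS_i$, provides $c'\in X$ with $\Phi_ic'=\Phi_ic$ and $\|c'\|_X\lesssim\|\Phi_ic\|_{\cS_i}$. Since $c$ is the preimage of least norm, (M3) gives
\begin{align*}
\|c\|_X^2\lesssim\|\Phi_ic\|_{\cS_i}^2\lesssim\langle A_ic,c\rangle_X.
\end{align*}
Hence the spectrum of $A_i$ on $X_i$ lies in an interval $[\alpha,\Lambda]$ with uniform constants $0<\alpha<\Lambda$.

Since $I_\tria w=u_\tria$, we have $R_\tria(w,f;\cdot)=0$. The identity \eqref{eq:gi} therefore reads
\begin{align*}
\langle M^*g_i,c'\rangle_X=\int_\Omega f\,\Phi_ic'-a_{\cS_i}(I_iw,\Phi_ic').
\end{align*}
In particular, $M^*g_i\in X_i$. Let $c_i\in X_i$ solve $A_ic_i=M^*g_i$, and set $x_i\coloneqq\Sigma c_i$ and $z_i\coloneqq Mc_i=Wx_i$. Then $\|z_i\|\lesssim\|c_i\|_X\lesssim\eta_\tria$. Since $\Phi_i$ is surjective by Lemmas~\ref{lem:synthesis} and~\ref{lem:companion}, the last identity shows
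\begin{align}\label{eq:solution}
u_{\cS_i}=I_i(w+x_i).
\end{align}

Property (i) follows from \eqref{eq:solution}, \eqref{eq:etadelta}, \eqref{eq:deltaW}, and Lemma~\ref{lem:summability}. In the situation of (ii), locality gives $I_iw=u_\tria$ and hence $u_\tria=u_{\cS_i}-I_ix_i$ on $\omega(T)$. The triangle inequality, \eqref{eq:etadelta}, and \eqref{eq:deltaW} prove (ii). Finally, the Richardson iteration for $A_ic_i=M^*g_i$ with initial value zero and step size $\tau\coloneqq1/\Lambda$ stays in $X_i$ and contracts with factor $\kappa\coloneqq1-\alpha/\Lambda$. Applying $M$ to its iterates gives \eqref{eq:Richardson} and proves (iii).
\end{proof}

Summing (i) over $T\in\cS_i$ and using (B2), we obtain the quasi-monotonicity
\begin{align}\label{eq:monotone}
\eta_{\tria'}\lesssim\eta_\tria\qquad\text{for every refinement }\tria'\text{ of }\tria.
\end{align}

\section{Optimal convergence}\label{sec:convergence}
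\subsection{Error and estimator}
We first compare the estimator with a quantity that does not depend on the method. Let $\bar f$ be the $L^2$ projection of $f$ onto piecewise polynomials of degree at most $k-2m$, with $\bar f=0$ if $k<2m$. We define
\begin{align*}
\osc(\tria)^2&\coloneqq\sum_{T\in\tria}h_T^{2m}\|f-\bar f\|_T^2+\sum_{F\not\subset\partial\Omega}\sum_{j=0}^{r-2m}h_F^{2m+2j+1}\|[\partial_\nu^j\bar f]\|_F^2,\\
\cE(\tria)^2&\coloneqq\sum_{T\in\tria}\min_{p\in\cP_k}\|D^m(u-p)\|_T^2+\osc(\tria)^2.
\end{align*}
The jump terms are absent if $r=2m-1$.

\begin{theorem}[Error and estimator]\label{thm:error}
All $\tria\in\mathbb T$ satisfy $\|u-u_\tria\|_\tria\lesssim\eta_\tria\eqsim\cE(\tria)$.
\end{theorem}
\begin{proof}
\textit{Step 1 (Consistency in the limit).} Take a chain starting at $\tria$ whose mesh size tends to zero. We claim that, for all $x,y\in H$,
\begin{align*}
a_{\cS_i}(I_ix,I_iy)\to a(x,y)\qquad\text{and}\qquad\|I_iy-y\|\to0.
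\end{align*}
By \eqref{eq:Bi}, Lemma~\ref{lem:analysis}, and the $L^2$ stability of $I_i$, it suffices to consider $x,y\in C_c^\infty(\Omega)$. For large $i$, only simplices with $\omega^2(T)\subset\Omega$ contribute. On such a patch, $x$ and $y$ differ from their Taylor polynomials of degree $m$ by $O(h_T^{m+1})$. By (M2a), (M2c), and scaling, we get $a_T(I_ix,I_iy)=\int_TD^mx:D^my+O(h_T|T|)$ and $\|I_iy-y\|_T=O(h_T|T|^{1/2})$. This proves the claim. Passing to the limit in \eqref{eq:gi} yields, for all $v\in P(\tria)$ and $y\in H$,
\begin{align}\label{eq:residual}
|a(u-Ev,y)-R_\tria(Ev,f;y)|\lesssim\eta_\tria(v,f)\|D^my\|.
\end{align}

\textit{Step 2 (Reliability).} For $v=u_\tria$ the functional $R_\tria$ in \eqref{eq:residual} vanishes. Hence $\|D^m(u-Eu_\tria)\|\lesssim\eta_\tria$, and \eqref{eq:Eglobal} gives $\|u-u_\tria\|_\tria\lesssim\eta_\tria$. Comparing $u$ with $\pi u_\tria$ and $\bar f$ with $L\pi u_\tria$, we obtain $\cE(\tria)\lesssim\eta_\tria$ from inverse estimates.

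\textit{Step 3 (Efficiency).} Let $v$ be the piecewise polynomial that attains the minima in $\cE(\tria)$ and satisfies $\int_TD^j(u-v)=0$ for all $j<m$ and $T\in\tria$. Poincar\'e and trace inequalities give $\|u-v\|_\tria\lesssim\cE(\tria)$. We bound $\eta_\tria(T;v,\bar f)$ by three terms on the patch $\cN(T)$: the weighted jumps of $v$ in $\|v\|_\tria$, the weighted jumps of $\bar f$ in $\osc(\tria)$, and the norm of
\begin{align}\label{eq:localres}
y\mapsto\int_\Omega(\bar fy-D^mv:D^my)\qquad\text{on }H_0^m(\operatorname{int}\omega(T)).
\end{align}
Indeed, suppose that these terms vanish. In the interior of the patch, $v\in H^m$ then solves $Lv=\bar f\in H^{r+1-2m}$ in the sense of distributions. Interior regularity gives $v\in H^{r+1}_{\mathrm{loc}}$, and so $\eta_\tria(T;v,\bar f)=0$. The asserted bound follows by scaling. The equation for $u$ bounds the norm of \eqref{eq:localres} by a multiple of $\|D^m(u-v)\|_{\omega(T)}+h_T^m\|f-\bar f\|_{\omega(T)}$. Thus $\eta_\tria(v,f)\lesssim\cE(\tria)$, and by \eqref{eq:Eglobal} the function $w\coloneqq Ev$ satisfies $\|D^m(u-w)\|\lesssim\cE(\tria)$.

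Set $e\coloneqq u_\tria-I_\tria w$ and $y\coloneqq Ee$. By \eqref{eq:Eglobal}, (M3), and \eqref{eq:residual},
\begin{align*}
\|D^my\|^2\lesssim a_\tria(e,e)=R_\tria(w,f;y)\lesssim\cE(\tria)\|D^my\|.
\end{align*}
Since $u_\tria=I_\tria(w+y)$, the bounds \eqref{eq:deltaW} and \eqref{eq:etadelta}, together with Lemmas~\ref{lem:analysis} and~\ref{lem:summability}, yield $\eta_\tria\lesssim\eta_\tria(v,f)+\|D^my\|\lesssim\cE(\tria)$.
\end{proof}

\subsection{Compactness and linear convergence}
The following lemma takes the place of both estimator reduction and quasi-orthogonality.

\begin{lemma}[Uniform compactness]\label{lem:compact}
For each $\eps>0$ there is $N_\eps\in\mathbb N$, independent of $f$, $\tria$, and the chain, with the following property. The indices in Proposition~\ref{prop:representation} can be partitioned into at most $N_\eps$ classes such that $\|z_i-z_j\|\leq\eps\eta_\tria$ whenever $i$ and $j$ lie in the same class.
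\end{lemma}
\begin{proof}
We may assume $\eta_\tria>0$. By Proposition~\ref{prop:representation}(iii), it suffices to prove the statement for $z_i^n$ with fixed $n$ and all $\eps>0$. We use induction on $n$. The case $n=0$ is trivial.

Take a partition for $z_i^n$ with tolerance $\eps$. Fix one class, and let $\bar z$ be one of the vectors $z_i^n$ in this class, so that $\|\bar z\|\lesssim\eta_\tria$. The numbers
\begin{align*}
t_i\coloneqq\sum_{\mu<i}\big(\gamma_{T_\mu}^2+|\bar z|_{T_\mu}^2\big)
\end{align*}
are nondecreasing. Lemma~\ref{lem:summability} and \eqref{eq:Bessel} give $t_i\lesssim\eta_\tria^2$. We can therefore split the class into $\lesssim1+\eps^{-2}$ subclasses in which $|t_i-t_j|\leq\eps^2\eta_\tria^2$. For $i,j$ in one subclass, \eqref{eq:Richardson} and \eqref{eq:increments} yield
\begin{align*}
\|z_i^{n+1}-z_j^{n+1}\|&\lesssim\|z_i^n-\bar z\|+\|z_j^n-\bar z\|+\|g_i-g_j\|+\|(B_i-B_j)\bar z\|\lesssim\eps\eta_\tria.
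\end{align*}
Since $\eps$ was arbitrary, this completes the induction.
\end{proof}

\begin{theorem}[Linear convergence]\label{thm:linear}
For each $\theta\in(0,1]$ there are $C>0$ and $\varrho\in(0,1)$, independent of $f$, such that
\begin{align*}
\eta_{\ell+n}\leq C\varrho^n\eta_\ell\qquad\text{for all }\ell,n\in\mathbb N_0.
\end{align*}
\end{theorem}
\begin{proof}
By (B2) there is a chain that starts at $\tria_\ell$ and passes through all $\tria_j=\cS_{i(j)}$ with $j\geq\ell$. Fix $\eps>0$ and choose one vector $z_i$ from each class of Lemma~\ref{lem:compact}. Let $\bar z_j$ be the vector chosen from the class of $i(j)$. Proposition~\ref{prop:representation}(i), \eqref{eq:Doerfler}, and \eqref{eq:Bessel} give
\begin{align*}
\theta\eta_j^2\leq\eta_j(\cM_j)^2\lesssim\sum_{T\in\cM_j}\big(\gamma_T^2+|\bar z_j|_T^2\big)+\eps^2\eta_\ell^2.
\end{align*}
Marked simplices are bisected, so the sets $\cM_j$ are pairwise disjoint subsets of $\mathbb F(\tria_\ell)$. There are at most $N_\eps$ different vectors $\bar z_j$. Summation over $j$, Lemma~\ref{lem:summability}, \eqref{eq:Bessel}, and \eqref{eq:monotone} therefore show
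\begin{align*}
n\theta\eta_{\ell+n}^2\lesssim\theta\sum_{j=\ell}^{\ell+n-1}\eta_j^2\lesssim(N_\eps+n\eps^2)\eta_\ell^2.
\end{align*}
We choose first $\eps$ small and then $n=n_0$ large to obtain $\eta_{\ell+n_0}\leq\eta_\ell/2$ for all $\ell$. Together with \eqref{eq:monotone}, this proves the theorem with $\varrho=2^{-1/n_0}$.
\end{proof}

\subsection{Sparsity and optimal rates}
The usual optimality proof shows that the simplices refined in a much better mesh carry a fixed, possibly small, fraction of the estimator. This is the origin of the restriction on $\theta$. We show instead that a set of comparable cardinality carries almost the entire estimator.

\begin{lemma}[Concentration of the estimator]\label{lem:concentration}
For each $\eps>0$ there is $C_\eps>0$, independent of $f$, such that for each $\tria\in\mathbb T$ and each refinement $\tria'$ of $\tria$ there exists $\cR\subset\tria$ with
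\begin{align*}
\#\cR\leq C_\eps(\#\tria'-\#\tria)\qquad\text{and}\qquad\eta_\tria(\tria\setminus\cR)\leq\eta_{\tria'}+\eps\eta_\tria.
\end{align*}
\end{lemma}
\begin{proof}
Take a chain with $\cS_0=\tria$ and $\cS_i=\tria'$. Then $\#\supp g_i\leq i\leq\#\tria'-\#\tria$. By Proposition~\ref{prop:representation}(iii) there is $n=n(\eps)$ with $\|z_i-z_i^n\|\leq\eps\eta_\tria$.

By Lemma~\ref{lem:synthesis}, the operator $G$ is a norm limit of sparse operators. Let $\widetilde G$ be sparse with $\|G-\widetilde G\|\leq1$, and let $\tilde z$ be the $n$-th iterate of \eqref{eq:Richardson} with $\widetilde G$ in place of $G$. Since $\|B_i\|\lesssim1$ and $\|g_i\|\lesssim\eta_\tria$, we have $\|z_i^n-\tilde z\|\leq C(n)\|G-\widetilde G\|\eta_\tria$. We fix $\widetilde G$, depending only on $\eps$, such that
\begin{align*}
\|z_i-\tilde z\|\leq2\eps\eta_\tria.
\end{align*}
The block diagonal operator $B_i$ does not enlarge supports, and $\widetilde G$ enlarges their cardinality at most by a fixed factor. Hence $\#\supp\tilde z\leq C(\eps)\,\#\supp g_i$. We set
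\begin{align*}
\cR\coloneqq\cN^2(\tria\setminus\tria')\cup\{T\in\tria\colon Q(T)\in\supp\tilde z\}.
\end{align*}
Since $\#(\tria\setminus\tria')\leq\#\tria'-\#\tria$, this set has the asserted cardinality. For $T\in\tria\setminus\cR$, Proposition~\ref{prop:representation}(ii) applies, and $|z_i|_T=|z_i-\tilde z|_T$. The triangle inequality and \eqref{eq:Bessel} give $\eta_\tria(\tria\setminus\cR)-\eta_{\tria'}\lesssim\eps\eta_\tria$. Rescaling $\eps$ concludes the proof.
\end{proof}

For $s>0$ we measure approximability by
\begin{align*}
|u,f|_s\coloneqq\sup_{N\in\mathbb N_0}(N+1)^s\min\{\cE(\tria)\colon\tria\in\mathbb T,\ \#\tria-\#\tria_0\leq N\}.
\end{align*}
By Theorem~\ref{thm:error}, replacing $\cE(\tria)$ by $\eta_\tria$ gives an equivalent quantity.

\begin{theorem}[Optimal rates]\label{thm:optimal}
Let the method be admissible, and let $\theta\in(0,1)$ and $s>0$ be arbitrary. Then there is $C>0$, independent of $f$, such that
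\begin{align*}
\|u-u_\ell\|_{\tria_\ell}+\eta_\ell\leq C\,|u,f|_s\,(\#\tria_\ell-\#\tria_0+1)^{-s}\qquad\text{for all }\ell\in\mathbb N_0.
\end{align*}
\end{theorem}
\begin{proof}
In this proof the constants may also depend on $\theta$, $s$, and $C_{\min}$. We may assume $|u,f|_s<\infty$ and $\eta_\ell>0$. Then $\eta_j>0$ for all $j\leq\ell$ by \eqref{eq:monotone}. Set $\eps\coloneqq\sqrt{1-\theta}/2$ and fix $j<\ell$.

For each $N\in\mathbb N_0$, apply (B3) to $\tria_j$ and a minimizing mesh in the definition of $|u,f|_s$. By Theorem~\ref{thm:error} and \eqref{eq:monotone}, this gives a refinement $\tria'$ of $\tria_j$ with
\begin{align*}
\#\tria'-\#\tria_j\leq N\qquad\text{and}\qquad\eta_{\tria'}\leq C_1|u,f|_s(N+1)^{-s},
\end{align*}
where $C_1$ is a uniform constant. Choose the least $N$ for which the right-hand side is at most $\eps\eta_j$. Then $N\lesssim|u,f|_s^{1/s}\eta_j^{-1/s}$. The set $\cR$ from Lemma~\ref{lem:concentration} satisfies
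\begin{align*}
\eta_j(\tria_j\setminus\cR)^2\leq4\eps^2\eta_j^2=(1-\theta)\eta_j^2.
\end{align*}
It thus fulfills \eqref{eq:Doerfler}, and so $\#\cM_j\leq C_{\min}\#\cR\lesssim|u,f|_s^{1/s}\eta_j^{-1/s}$.

The closure estimate (B4), the bound $\eta_0\lesssim|u,f|_s$, and Theorem~\ref{thm:linear} yield
\begin{align*}
\#\tria_\ell-\#\tria_0+1\lesssim|u,f|_s^{1/s}\sum_{j=0}^{\ell}\eta_j^{-1/s}\lesssim|u,f|_s^{1/s}\eta_\ell^{-1/s}.
\end{align*}
This bounds $\eta_\ell$, and Theorem~\ref{thm:error} bounds the error.
\end{proof}

\begin{remark}[Other estimators]\label{rem:estimators}
Theorems~\ref{thm:linear} and~\ref{thm:optimal} remain valid if the loop is driven by indicators with $\tilde\eta_\tria(T)\lesssim\eta_\tria(\cN(T))$ and $\eta_\tria(T)\lesssim\tilde\eta_\tria(\cN(T))$. In the first proof, Proposition~\ref{prop:representation}(i) bounds these indicators as well. In the second, one replaces $\cR$ by $\cN(\cR)$ and decreases $\eps$ by a fixed factor.
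\end{remark}

\section{Applications}\label{sec:applications}
\subsection{Conforming elements}
Let $V(\tria)\subset H$ be a finite element space whose degrees of freedom are attached to subsimplices and involve derivatives of order at most $r$, and let $a_T(v,\phi)\coloneqq\int_TD^mv:D^m\phi$. Then (M2c) and (M3) are immediate. Condition (M2b) follows from piecewise integration by parts, since the derivatives of $p$ up to order $2m-1$ do not jump across the interior faces of the simplices in $\cU$.

We define $\cA_\tria$ by averaging the degrees of freedom of each subsimplex over the simplices that contain it. At a boundary subsimplex we then project the averaged derivatives of each order orthogonally onto the values permitted by the boundary conditions. This is a local projection onto $V(\tria)$. A function in $K(\cN(T))$ has single-valued derivatives up to order $r$ on $T$ and satisfies the boundary conditions there, which gives (M2a). Hence the method is admissible if the shape functions contain $\cP_k$ and depend only on $T$, compatibly with translations and dilations.

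\begin{corollary}[Conforming elements]
Theorem~\ref{thm:optimal} holds for every $\theta\in(0,1)$ and each of the following elements.
\begin{center}
\begin{tabular}{lcccc}
Element & $d$ & $m$ & $k$ & $r$\\ \hline
Lagrange & $\geq2$ & $1$ & $\geq1$ & $1$\\
Hsieh--Clough--Tocher (barycentric split) \cite{Ciarlet2002} & $2$ & $2$ & $3$ & $3$\\
Argyris \cite{Ciarlet2002} & $2$ & $2$ & $5$ & $3$\\
Singular Zienkiewicz triangle \cite{Ciarlet2002} & $2$ & $2$ & $2$ & $3$\\
\v{Z}en\'{\i}\v{s}ek \cite{Zenisek73} & $3$ & $2$ & $9$ & $4$\\
Reduced and singular Zienkiewicz tetrahedra \cite{Storn26} & $3$ & $2$ & $2$ & $3$\\
Cubic singular Zienkiewicz tetrahedron \cite{Storn26} & $3$ & $2$ & $3$ & $3$
\end{tabular}
\end{center}
\end{corollary}
\begin{proof}
The required properties are classical for the first five rows. For the last two rows, \cite[Sec.~3]{Storn26} shows that the shape functions lie in $W^{2,\infty}(T)$ and contain $\cP_2$ and $\cP_3$, respectively. It also shows that the degrees of freedom, which involve only values and gradients, are unisolvent and determine the traces of the function and its gradient on each face. The shape functions are rational in the barycentric coordinates, with coefficients that are invariant under translations and dilations.
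\end{proof}

\begin{remark}[Numerical quadrature]
The experiments in \cite[Sec.~5.2]{Storn26} leave open whether a fixed quadrature rule preserves convergence for rational elements. The following modified form does, with optimal rates. Let $\pi'$ be the $L^2(T)$ projection onto matrix-valued polynomials of degree at most $k-2$, and set
\begin{align*}
a_T(v,\phi)\coloneqq\int_T\pi'D^2v:\pi'D^2\phi+s_T(v,\phi).
\end{align*}
Here $s_T$ applies a fixed symmetric quadrature rule to $(1-\pi')D^2v:(1-\pi')D^2\phi$. Suppose that $s_T$ is positive definite on $P(T)/\cP_k$. Then scaling gives (M3). The form is exact if one argument lies in $\cP_k$, which gives (M2). Thus products of two rational functions need not be integrated exactly.
\end{remark}

\subsection{Interior penalty methods}
Let $m=r=1$, $P(T)=\cP_k$, and $\cA_\tria=\operatorname{id}$. With the usual averages $\{\cdot\}$ and a penalty $\sigma>0$, the symmetric interior penalty form \cite{Arnold82} reads
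\begin{align*}
a_\tria(v,\phi)=\int_\Omega\nabla v\cdot\nabla\phi+\sum_F\int_F\Big(\frac\sigma{h_F}[v][\phi]-\{\partial_\nu v\}[\phi]-[v]\{\partial_\nu\phi\}\Big).
\end{align*}
For $m=2$, $r=3$, and $k\geq2$, the $C^0$ interior penalty method \cite{BrennerSung05} uses Lagrange elements with zero boundary values, nodal averaging $\cA_\tria$, and
\begin{align*}
a_\tria(v,\phi)=\int_\Omega D^2v:D^2\phi+\sum_F\int_F\Big(\frac\sigma{h_F}[\partial_\nu v][\partial_\nu\phi]-\{\partial_\nu^2v\}[\partial_\nu\phi]-[\partial_\nu v]\{\partial_\nu^2\phi\}\Big).
\end{align*}

\begin{corollary}[Interior penalty methods]
For both methods, Theorem~\ref{thm:optimal} holds for every $\theta\in(0,1)$ and every penalty $\sigma$ for which \textup{(M3)} is satisfied.
\end{corollary}
\begin{proof}
We distribute each face term equally among the adjacent simplices. Then (M1) and (M2a) are clear, and (M2b) is the usual consistency, obtained by piecewise integration by parts. For (M2c), note that a global polynomial has no interior jumps and that the averages contain only derivatives of order $m$.
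\end{proof}

\begin{remark}[Scope]
Our proofs use constant coefficients, homogeneous Dirichlet conditions, and exact discrete solutions. The constant in Theorem~\ref{thm:optimal} is not explicit, and our bound for it deteriorates as $\theta\to0$ or $\theta\to1$.
\end{remark}

\end{document}
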